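\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\Mb}{\overline M}
\newcommand{\p}{\partial}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title[Unstable homology above the middle dimension]{The unstable homology of the mapping class groups above the middle dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mapping class group of a surface of genus $g$ with $n$ boundary components has homology of rank at least $1.32^g\,k^{(1-o(1))k}$ in degree $4g-k$. This holds in every degree from the middle dimension $3g-3+2n$ up to a bounded distance from the top. For $n\le 1$ it follows that the rank grows exactly exponentially when $k$ is large and fixed, and like $g^{\Theta(g)}$ when $k$ is proportional to $g$. We also prove the conjecture of Payne and Willwacher that $H_c^{2g+k}(M_g)$ grows at least exponentially for all but finitely many $k$. The classes are built from graphs of elliptic curves decorated by cusp forms.
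\end{abstract}

\maketitle

\section{Introduction}

Write $S_{g,n}$ for a compact oriented surface of genus $g\ge2$ with $n\ge0$ boundary circles. We study the group
\[\cM(S_{g,n};\p)=\pi_0\operatorname{Diff}^+(S_{g,n};\p S_{g,n})\]
through the ranks of its integral homology groups,
\[b_i(g,n)=\operatorname{rank}H_i(\cM(S_{g,n};\p);\bZ).\]
These are the Betti numbers of a moduli space of complex dimension $3g-3+2n$. We call this number the \emph{middle dimension}. By Harer \cite{Harer}, $b_i(g,n)$ vanishes for $i>4g-4+2n$, and for $i>4g-5$ if $n=0$.

In degrees up to about $2g/3$ the homology is stable, and it is described by the theorem of Madsen and Weiss \cite{MW}. The stable classes are a very small part of the whole. The Euler characteristic computed by Harer and Zagier \cite{HZ} forces the sum of the Betti numbers to be at least $g^{(2-o(1))g}$, without saying in which degrees these classes lie. Finding them is known as the dark matter problem \cite{Margalit}. In this paper we construct super-exponentially many classes in prescribed degrees.

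\subsection{Graph complexes and unstable classes.}

For $n\geq1$, Godin \cite{Godin} constructed a finite complex of bordered fat graphs whose homology is $H_*(\cM(S_{g,n};\p);\bZ)$, and she computed this homology for $S_{1,1}$, $S_{1,2}$ and $S_{2,1}$. Integral computations with finite models of this kind have since been carried out, in large part, for $S_{3,1}$; see \cite{BBK}.

For large genus the known families come from other graph complexes. Let $\beta_0\approx1.3247$ be the real root of $x^3=x+1$. Chan, Galatius and Payne \cite{CGP} proved that $b_{4g-6}(g,0)\ge\beta^g$ for $1<\beta<\beta_0$ and large $g$. Payne and Willwacher \cite{PW2,PW11} proved that
\[b_{4g-6-k}(g,0)=\dim H_c^{2g+k}(M_g;\bQ)\]
grows at least exponentially for finitely many more values of $k$. They conjectured that this holds for all but finitely many $k\geq 0$ \cite[Conjecture 1.3]{PW11}. After the work of Canning, Larson, Payne and Willwacher \cite{CLPW}, it is known for
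\begin{equation}\label{eq:known}
0\le k\le73,\qquad k\notin\{1,4,7,71\}.
\end{equation}
Near the middle dimension much less is known. For instance, the nonvanishing of $b_{30}(11,0)$ was first proved in \cite{CLPW}.

\subsection{Results.}

Our main theorem covers all degrees from the middle dimension upwards, apart from a bounded number at the top.

\begin{theorem}\label{thm:main}
Fix $n\ge0$, $\epsilon>0$ and $1<\beta<\beta_0$. There is a constant $k_0$ such that
\[b_{4g-k}(g,n)\ \ge\ \beta^{g}\,k^{(1-\epsilon)k}\]
for all $g$ and $k$ with $k\ge k_0$ and $4g-k\ge 3g-3+2n$.
\end{theorem}

In particular none of these homology groups vanishes, and
\[\dim H^{3g-3}(M_g;\bQ)\ge g^{(1-o(1))g}.\]
For $n\le1$, the slit model of moduli space gives the upper bound $b_{4g-k}(g,n)\le e^kk^{2g}$ (Proposition \ref{prop:upper}). The two bounds together give the following.

\begin{corollary}\label{cor:growth}
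Let $n\le1$ and let $g\to\infty$.
\begin{enumerate}
\item For each sufficiently large fixed $k$, $\log b_{4g-k}(g,n)$ is bounded above and below by positive multiples of $g$.
\item If $i\ge3g-3+2n$ and $i/g\to\alpha$ with $3\le\alpha<4$, then
\[g^{(4-\alpha-o(1))g}\le b_i(g,n)\le g^{(2+o(1))g}.\]
\end{enumerate}
\end{corollary}

The case $n=0$ of Theorem \ref{thm:main} proves the conjecture of Payne and Willwacher. A few small graphs make the set of possible exceptions explicit.

\begin{theorem}\label{thm:PW}
Let $k=71$ or $k\ge74$, and let $1<\beta<\beta_0$. Then $\dim H_c^{2g+k}(M_g;\bQ)\ge\beta^g$ for all large $g$. Hence, by \eqref{eq:known}, this dimension grows at least exponentially for every $k\ge0$ except possibly $1$, $4$ and $7$.
\end{theorem}

Both theorems come from one construction, Theorem \ref{thm:graphs}. We take a graph and put an elliptic curve, with a top-degree holomorphic form, at every vertex. The number of such graphs accounts for the factor $k^{(1-\epsilon)k}$. To move up from the middle dimension we attach classes of Chan, Galatius and Payne as tails, which accounts for the factor $\beta^g$. We prove that the resulting cocycles are independent by writing down dual cycles. Contracting a single edge in one of these cycles never produces a vertex of genus greater than two. We therefore need no information about moduli spaces of higher genus.

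\subsection{Remark.}

The closest earlier results are the injections of \cite[Theorem 1.1]{PW11} and \cite{CLPW}. There, graph cohomology classes are attached to a single elliptic vertex carrying the cusp form of weight $12$ or $16$. Our use of tails is modelled on theirs. Those papers rely on a description of the holomorphic $11$-forms and $15$-forms on $\Mb_{g,n}$ for all $g$; such descriptions are extended to degree at most $18$ in \cite{FA}. What is new here is the use of many elliptic vertices and of all weights, and the dual cycles which make this possible. Products of cusp forms on boundary strata were used earlier by Graber and Pandharipande \cite{GP} to detect non-tautological classes. The upper bound is a direct consequence of work of B\"odigheimer, Ehrenfried and Visy, and we include it for comparison.

Several questions remain open. We do not close the gap between the exponents in Corollary \ref{cor:growth}, we say nothing new below the middle dimension, and we give no lower bound for torsion. We also leave the cases $k=1,4,7$ of Theorem \ref{thm:PW}. For $k=1$, Payne and Willwacher ask whether the group always vanishes \cite{PW11}.

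\section{A graph complex of holomorphic forms.}

We first recall a graph complex whose homology bounds $b_i(g,n)$ from below. We then give the two facts about holomorphic forms which we need in order to compute in it. Moduli spaces are regarded as stacks, and coefficients are complex until Section \ref{sec:upper}.

\subsection{The complex.}

Let $\Gamma$ be a stable graph of genus $g$ with $n$ numbered legs. Each vertex $v$ has a genus $g_v$ and a set $H_v$ of incident half-edges and legs. Put
\[\Mb_\Gamma=\prod_v\Mb_{g_v,H_v},\qquad \Omega^w(\Gamma)=H^0(\Mb_\Gamma,\Omega^w).\]
Each edge $e$ determines a gluing map $\xi_e:\Mb_\Gamma\to\Mb_{\Gamma/e}$. An \emph{orientation} of a graph is an expression $o=\pm e_1\wedge\dots\wedge e_m$ which lists its edges. We write $\iota_e(e\wedge o')=o'$.

Let $K_j(g,n)$ be the vector space spanned by triples $(\Gamma,o,\lambda)$, where $\Gamma$ has $m$ edges and $\lambda$ is a linear functional on $\Omega^{j-m}(\Gamma)$. These symbols are linear in $\lambda$ and odd in $o$, and isomorphic triples are identified. The boundary map is
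\[\p(\Gamma,o,\lambda)=\sum_e(\Gamma/e,\ \iota_eo,\ \lambda\circ\xi_e^*).\]
A cochain thus assigns a holomorphic form to every oriented stable graph, compatibly with isomorphisms and changes of orientation.

The cochain complex is the sum of the parts of Hodge type $(w,0)$ of the first page of Deligne's weight spectral sequence for $M_{g,n}\subset\Mb_{g,n}$. This page is also called the Getzler--Kapranov complex. The spectral sequence degenerates at the second page, so
\begin{equation}\label{eq:GK}
H_j(K_*(g,n))^*\cong\bigoplus_w\big(\operatorname{gr}^W_wH^j_c(M_{g,n})\big)^{w,0}.
\end{equation}
See \cite{Deligne} and \cite[Section 2]{CLPW}.

\begin{lemma}\label{lem:compare}
If $i+j=6g-6+3n$, then $b_i(g,n)\ge\dim H_j(K_*(g,n))$.
\end{lemma}

\begin{proof}
Let $\pi:X\to M_{g,n}$ be the principal $(\bC^*)^n$-bundle of nonzero tangent vectors at the marked points. The orbifold $X$ is a classifying space for $\cM(S_{g,n};\p)$, and it has real dimension $6g-6+4n$. Hence $H_i(X)\cong H_c^{j+n}(X)$.

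The sheaf $R^{n+a}\pi_!\bQ$ is a sum of $\binom na$ copies of $\bQ(-a)$. All Hodge types $(p,q)$ in $H_c^*(M_{g,n})$ have $p,q\ge0$. So only the row $a=0$ of the Leray spectral sequence contains types $(w,0)$, and $H_c^{j+n}(X)$ and $H_c^j(M_{g,n})$ have the same Hodge numbers of these types. Now apply \eqref{eq:GK}.
\end{proof}

\subsection{Forms in genus one and two.}

Describe a point of $M_{1,H}$ as a curve $\bC/(\bZ+\tau\bZ)$ with points $z=(z_a)_{a\in H}$, given up to translation. Let $V_H=\bC^H/\bC(1,\dots,1)$, and let $\mathcal S_m$ be the space of cusp forms of weight $m$ for $SL_2(\bZ)$. For $r\ge1$ there is a classical isomorphism
\begin{equation}\label{eq:genus1}
\begin{aligned}
\mathcal S_{r+2}\otimes\textstyle\bigwedge^rV_H^*&\ \cong\ H^0(\Mb_{1,H},\Omega^{r+1}),\\
f\otimes\ell_1\wedge\dots\wedge\ell_r&\ \mapsto\ f(\tau)\,d\tau\wedge d\ell_1(z)\wedge\dots\wedge d\ell_r(z);
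\end{aligned}
\end{equation}
see \cite[Section 2]{CLP} or \cite[Section 3]{FA}. An element $\phi\in\mathcal S_{r+2}^*$ and vectors $y_1,\dots,y_r\in\bC^H$ therefore define a functional $\phi\otimes y_1\wedge\dots\wedge y_r$ on these forms.

Suppose that $a\in H$ belongs to an edge leading to a vertex of genus zero, whose other half-edges form the set $H'$. Pulling a form back along the gluing map of this edge sets $z_{a'}=z_a$ for all $a'\in H'$. So contracting the edge acts on the functional by applying the following rule to each vector $y_l$.
\begin{equation}\label{eq:rule}
\text{\emph{The coordinate at $a$ is removed and copied to every element of $H'$.}}
\end{equation}

The next lemma shows that contracting an edge between two such vertices of genus one gives zero.

\begin{lemma}\label{lem:genus2}
Let $\xi:\Mb_{1,A\cup\{a\}}\times\Mb_{1,B\cup\{b\}}\to\Mb_{2,A\cup B}$ be the gluing map. If $\eta$ is a holomorphic form of degree $w>0$ on $\Mb_{2,A\cup B}$, then $\xi^*\eta=0$.
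\end{lemma}

We deduce this from a theorem of Petersen \cite[Theorem 2.1 and Remark 2.2]{Petersen} on the irreducible symplectic local systems $\mathbb V$ on the moduli space $\cA_2$ of principally polarized abelian surfaces. For nontrivial $\mathbb V$, it states that $H_c^p(\cA_2;\mathbb V)$ vanishes for $p>4$, and that it is a sum of Tate Hodge structures for $p=4$. We also have $H^*(\cA_2;\bQ)=\bQ\oplus\bQ(-1)$. By Poincar\'e duality, for every $\mathbb V$,
\begin{equation}\label{eq:Tate}
H^p(\cA_2;\mathbb V)\text{ has only Hodge types $(q,q)$ when $p\le2$.}
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:genus2}]
For a smooth stack $Z$, let $P^w(Z)$ be the part of type $(w,0)$ of $W_wH^w(Z)$. If $Z$ is proper, this is the space of holomorphic $w$-forms. Restriction to a dense open substack is an isomorphism on $P^w$, because cohomology supported in positive codimension has only Hodge types $(p,q)$ with $p,q\ge1$.

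Let $N=|A\cup B|$, and let $Y\to\cA_2$ be the $N$th fibre power of the universal abelian surface. The divisor classes $2x_i-K$ define an Abel--Jacobi map $M_{2,N}\to Y$. It extends to a map $u:U\to Y$ on the locus $U\subset\Mb_{2,N}$ of curves of compact type.

We claim that $u^*:P^w(Y)\to P^w(U)$ is onto. Over the open substack $M_2\subset\cA_2$, the Abel--Jacobi map is defined on the whole $N$th fibre power $C^N$ of the universal curve. The map $C^N\to Y|_{M_2}$ is surjective on the cohomology of the fibres. Both families are smooth and projective over $M_2$, so their Leray spectral sequences degenerate and their local systems are semisimple \cite{Deligne}. Thus $H^w(Y|_{M_2})\to H^w(C^N)$ is onto. By strictness it is onto on $P^w$. The claim follows, since $M_{2,N}$ is dense and open in both $C^N$ and $U$.

Choose $y\in P^w(Y)$ with $u^*y=[\eta]|_U$. Let $L$ denote the Leray filtration of $Y\to\cA_2$. The local systems of this family are sums of Tate twists of the $\mathbb V$ above. By \eqref{eq:Tate}, $H^w(Y)/L^3$ has no part of type $(w,0)$. Hence $y\in L^3$.

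On $Z=M_{1,A\cup\{a\}}\times M_{1,B\cup\{b\}}$, the map $u\circ\xi$ factors through the pullback of $Y$ to $\cA_1\times\cA_1$. For that family $L^3=0$, since $\cA_1\times\cA_1$ has rational cohomological dimension two. So the class of $\xi^*\eta$ vanishes in $P^w(Z)$, and therefore $\xi^*\eta=0$.
\end{proof}

\section{Elliptic graphs and their homology classes.}

In this section we attach a family of cocycles and a dual family of cycles of $K_*(g,n)$ to each suitably decorated graph.

\subsection{Elliptic graphs.}

Let $G^{(h)}_*$ be Kontsevich's graph complex. It is spanned by oriented connected graphs $(\gamma,o)$ of first Betti number $h$, without loops and with all vertices at least trivalent. It is graded by the number of edges, and its boundary is $\p(\gamma,o)=\sum_e(\gamma/e,\iota_eo)$. A graph with parallel edges has an orientation-reversing automorphism and is zero, so the complex is spanned by simple graphs. Put
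\[\cT_h=H_{2h}(G_*^{(h)}).\]
The following result rests on theorems of Willwacher \cite{Willwacher} and Brown \cite{Brown}.

\begin{theorem}[\cite{CGP}]\label{thm:CGP}
The space $\cT_h$ is nonzero for $h=3$, $h=5$ and $h\ge7$. If $1<\beta<\beta_0$, then $\dim\cT_h\ge\beta^h$ for all large $h$.
\end{theorem}

Fix a basis of each space $\mathcal S_m$.

\begin{definition}
An \textbf{elliptic graph} $G$ is a connected simple graph with at least one edge, together with the following data.
\begin{enumerate}
\item There are $n$ numbered legs, each attached to a vertex.
\item There is a finite set of \emph{slots}. Each slot $t$ is attached to a vertex and carries an integer $h_t\ge3$, its genus.
\item Each vertex $v$ has a \emph{colour} $f_v$, which is an element of the basis of $\mathcal S_{n_v+1}$. Here the \emph{valence} $n_v$ is the number of half-edges, legs and slots at $v$.
\end{enumerate}
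We call $G$ \textbf{rigid} if it has no nontrivial automorphism preserving these data.
\end{definition}

If $G$ has $E$ edges and $T$ slots, we define its \emph{genus} and its \emph{degree} to be
\begin{equation}\label{eq:gi}
g=E+1+\sum_th_t,\qquad i=3g-3+2n+\sum_t(h_t-2).
\end{equation}
It follows that
\begin{equation}\label{eq:k}
4g-i=E+2T+4-2n.
\end{equation}

\begin{theorem}\label{thm:graphs}
Let $\mathcal G$ be a set of pairwise non-isomorphic rigid elliptic graphs of genus $g$ and degree $i$ with $n$ legs. Then
\[b_i(g,n)\ \ge\ \sum_{G\in\mathcal G}\ \prod_{t}\dim\cT_{h_t},\]
where $t$ runs over the slots of $G$.
\end{theorem}

The proof takes the rest of this section. For each $G$, fix an orientation $o_G$, an order of the vertices and an order of the slots. At each vertex $v$, choose a half-edge $a_v$ belonging to an edge of $G$. Let $I_v$ be the set of the other $n_v-1$ half-edges, legs and slots at $v$, in some fixed order.

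\subsection{The cocycles.}

Let $\alpha$ be a cocycle of degree $2h$ on $G_*^{(h)}$. Define a cochain $\tilde\alpha$ on $K_*(h,1)$, with values in constant functions, as follows. On a graph obtained from a generator $(\gamma,o)$ of $G^{(h)}_*$ by attaching the leg at a vertex, its value is $\alpha(\gamma,o)$. On every other stable graph it is zero.

\begin{lemma}\label{lem:tilde}
The cochain $\tilde\alpha$ is a cocycle.
\end{lemma}

\begin{proof}
We evaluate $\tilde\alpha$ on the boundary of a stable graph $\Gamma$. If $\Gamma$ has a loop or a vertex of positive genus, then so does each $\Gamma/e$, and we get zero. We may therefore assume that $\Gamma$ is simple and that its vertices have genus zero. If the vertex carrying the leg meets at least three edges, we get $\alpha(\p\gamma)=0$, where $\gamma$ is $\Gamma$ without its leg. Otherwise that vertex meets exactly two edges, and only their contractions contribute. After the leg is deleted, they give the same graph with opposite orientations.
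\end{proof}

Given stable graphs $\Gamma_t$ of genus $h_t$ with one leg, form a stable graph $G[\Gamma_t]$ as follows. Give every vertex of $G$ genus one, and join each slot $t$ to the leg of $\Gamma_t$ to make an edge $b_t$. The result has genus $g$. Orientations $o_t$ of the $\Gamma_t$ give it the orientation $o_G\wedge\bigwedge_t(b_t\wedge o_t)$. For a vertex $v$ of $G$, put
\[\omega_v=f_v(\tau)\,d\tau\wedge\bigwedge_{a\in I_v}d(z_a-z_{a_v}).\]
This is a holomorphic form of top degree on $\Mb_{1,n_v}$.

Now choose a cocycle $\alpha_t$ of degree $2h_t$ on $G^{(h_t)}_*$ for each slot. We define a cochain $c(G,\alpha)$. Its value on an oriented stable graph is the sum, over all ways of presenting that graph as $G[\Gamma_t]$, of the forms
\[\pm\prod_t\tilde\alpha_t(\Gamma_t,o_t)\cdot\bigwedge_v\omega_v.\]
The sign compares the two orientations. Each $\Gamma_t$ in a nonzero term has only vertices of genus zero. So a presentation amounts to an identification of the genus one part of the graph with the uncoloured graph $G$.

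The forms have degree $\sum n_v=2E+T+n$, and the graphs have $E+T+2\sum h_t$ edges. By \eqref{eq:gi}, the cochain has degree
\begin{equation}\label{eq:j}
j=3E+2T+n+2\sum_th_t=6g-6+3n-i.
\end{equation}

\begin{lemma}\label{lem:cocycle}
The cochain $c(G,\alpha)$ is a cocycle.
\end{lemma}

\begin{proof}
The value of its coboundary on a graph $\Gamma$ is a sum over edges $e$ of $\Gamma$ and presentations $\Gamma/e=G[\Gamma_t]$. If $e$ is contracted to a vertex $v$ of $G$, the term involves the pullback of $\omega_v$ to a boundary divisor of $\Mb_{1,n_v}$. This is zero for reasons of dimension. In every other term, the presentation of $\Gamma/e$ comes from a presentation $\Gamma=G[\Gamma_t']$, and $e$ is an edge of one of the $\Gamma'_t$. For a fixed presentation of $\Gamma$ and a fixed $t$, these terms sum to zero by Lemma \ref{lem:tilde}.
\end{proof}

\subsection{The cycles.}

The graphs $G[\Gamma_t]$ alone do not give a cycle, because the edges $b_t$ can be contracted. We correct this one tail at a time.

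A \emph{rooted graph} is an oriented connected graph with a root vertex $*$ and a vector $y\in\bC^{H_*}$. All vertices other than the root must be at least trivalent. We take linear combinations of rooted graphs, linear in $y$, odd in the orientation, and up to isomorphism. The boundary of a rooted graph without loops is the sum of its edge contractions. When an edge at the root is contracted, $y$ changes by the rule \eqref{eq:rule}. We write $[x]$ for the basis vector of a half-edge $x$.

Let $(\gamma,o)$ be a generator of $G_*^{(h)}$, let $u$ be a vertex of $\gamma$, and let $x$ be a half-edge at $u$. We define three rooted graphs.
\begin{itemize}
\item $W(\gamma,x)$ is $(\gamma,o)$ with root $u$ and vector $[x]$.
\item $B(\gamma,u)$ has a new root, joined to $u$ by a new edge $b$. Its vector is the basis vector of the half-edge of $b$ at the root.
\item $D(\gamma,x)$ is obtained from the graph $B(\gamma,u)$ by moving $x$ from $u$ to the root. Thus the root subdivides an edge of $\gamma$. Its vector is $[x]$.
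\end{itemize}
The last two are oriented by $b\wedge o$. Put
\[\Phi(\gamma)=\sum_u(\val(u)-2)\,B(\gamma,u)+\sum_xD(\gamma,x),\]
where the sums run over all vertices and all half-edges of $\gamma$. This expression is odd in $o$ and compatible with isomorphisms. It therefore defines a linear map on $G_*^{(h)}$.

\begin{lemma}\label{lem:Phi}
We have $\p\Phi(\gamma)=-\Phi(\p\gamma)$.
\end{lemma}

\begin{proof}
We may assume that $\gamma$ is simple. We first contract the edges at the root. In $B(\gamma,u)$, contracting $b$ gives $\sum_{x\in H_u}W(\gamma,x)$. In $D(\gamma,x)$, contracting $b$ gives $W(\gamma,x)$.

The other edge at the root of $D(\gamma,x)$ is $e=\{x,\bar x\}$. Let $u'$ be the vertex of $\bar x$, and write $o=e\wedge o'$. Contracting $e$ gives a copy of $\gamma$ in which $b$ takes the place of $e$. Its orientation is $\iota_e(b\wedge e\wedge o')=-b\wedge o'$, which corresponds to $-o$. By \eqref{eq:rule}, this term is
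\[-\sum_{x'\in H_{u'}\setminus\{\bar x\}}W(\gamma,x').\]
For a half-edge $x'$ at a vertex $u$, the total coefficient of $W(\gamma,x')$ is therefore
\[(\val(u)-2)+1-(\val(u)-1)=0.\]

Contracting an edge $e$ away from the root turns $B(\gamma,u)$ into $-B(\gamma/e,\bar u)$, where $\bar u$ is the image of $u$. It turns $D(\gamma,x)$ into $-D(\gamma/e,x)$. The numbers $\val(u)-2$ add when two vertices merge, so these terms sum to $-\Phi(\p\gamma)$.
\end{proof}

Suppose that for each slot $t$ of $G$ we are given a rooted graph $(\Delta_t,o_t,y_t)$ of first Betti number $h_t$. Give the vertices of $G$ genus one, delete each slot $t$, and identify the root of $\Delta_t$ with the vertex which carried $t$. All other vertices have genus zero. Orient this stable graph by $o_G\wedge\bigwedge_to_t$. At a vertex $v$ of $G$, use the functional
\[f_v^*\otimes\bigwedge_{a\in I_v}y_a\]
on forms of degree $n_v$. Here $f_v^*$ belongs to the dual basis. For a half-edge or leg $a$ of $G$ we put $y_a=[a]$, and for a slot $t$ we extend $y_t$ by zero. At the vertices of genus zero, use the functional $1$ on constants. This defines an element $G\langle\Delta_t\rangle$ of $K_*(g,n)$ which is multilinear in the $\Delta_t$.

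For cycles $\gamma_t\in G_{2h_t}^{(h_t)}$, put
\[z(G,\gamma)=G\langle\Phi(\gamma_t)\rangle.\]
This chain has the degree $j$ of \eqref{eq:j}.

\begin{lemma}\label{lem:cycle}
The chain $z(G,\gamma)$ is a cycle.
\end{lemma}

\begin{proof}
An edge of $G$ joins two distinct vertices of genus one, whose functionals have positive degree. Contracting it gives zero by Lemma \ref{lem:genus2}.

Every other edge lies in one of the rooted graphs $\Delta_t$, and it is not a loop. By \eqref{eq:rule}, contracting it changes $y_t$ exactly as in the boundary of a rooted graph. The other vectors vanish on the half-edges of $\Delta_t$, so they are just extended by zero. Hence $\p z(G,\gamma)$ is a signed sum over the slots $t$ of the chains obtained by replacing $\Phi(\gamma_t)$ with $\p\Phi(\gamma_t)$. These vanish by Lemma \ref{lem:Phi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graphs}]
Let $G,G'\in\mathcal G$. We evaluate $c(G',\alpha)$ on $z(G,\gamma)$. In each term of the cycle, the functional at a vertex $v$ of $G$ has degree $n_v$. The cocycle has a form of top degree at every vertex of genus one. So a term can contribute only if each $v$ has valence exactly $n_v$ in it. This excludes every term involving a graph $D(\gamma_t,x)$.

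In the remaining terms, a presentation of the graph as $G'[\Gamma_t]$ is an isomorphism of uncoloured elliptic graphs $G'\to G$. Because the $f_v^*$ are taken from the dual basis, it contributes only if it preserves colours. Then $G'=G$, and by rigidity the isomorphism is the identity. The functional at $v$ takes the value $1$ on $\omega_v$. A connected graph of first Betti number $h$ satisfies $\sum_u(\val(u)-2)=2h-2$. We obtain
\[\big\langle c(G',\alpha),z(G,\gamma)\big\rangle=
\begin{cases}\pm\prod_t(2h_t-2)\,\alpha_t(\gamma_t)&G'=G,\\0&G'\ne G.\end{cases}\]

Let the $\gamma_t$ run through representatives of a basis of $\cT_{h_t}$, and let the $\alpha_t$ run through representatives of the dual basis. The matrix of pairings is then diagonal with nonzero diagonal entries. By Lemmas \ref{lem:cocycle} and \ref{lem:cycle}, the $z(G,\gamma)$ are independent in $H_j(K_*(g,n))$. The theorem follows from \eqref{eq:j} and Lemma \ref{lem:compare}.
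\end{proof}

\section{Computations.}

It remains to supply rigid elliptic graphs. Recall that $\mathcal S_m\ne0$ for $m=12$ and for even $m\ge16$, and that $\dim\mathcal S_m$ tends to infinity with even $m$. The possible valences are therefore $11$ and the odd numbers from $15$ on.

\subsection{Large graphs.}

\begin{lemma}\label{lem:count}
Fix $n$, $T$ and $\epsilon>0$. For all large $E$ and any prescribed genera of $T$ slots, there are at least $E^{(1-\epsilon)E}$ pairwise non-isomorphic rigid elliptic graphs with $E$ edges, $n$ legs and these slots.
\end{lemma}

\begin{proof}
Choose an odd number $d\geq 15$ with $(d-2)/(d+1)>1-\epsilon$ and $\dim\mathcal S_{d+3}\ge4$. Write
\[E=d(d+1)N+15(n+T)+\ell,\qquad 3\le\ell<d(d+1)+3.\]
For large $E$ we have $N\ge d$ and $dN\ge10(n+T)+\ell$.

Take vertices $a_{p,x}$ and $b_{q,x}$, for $1\le p,q\le d$ and $x\in\bZ/N$. Take permutations $\pi_{pq}$ of $\bZ/N$ with
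\[\pi_{1q}(x)=x,\qquad \pi_{2q}(x)=x+q.\]
The other $d(d-2)$ permutations are arbitrary. All further choices below are made once, independently of the permutations.
\begin{enumerate}
\item Join $b_{q,x}$ to $a_{p,\pi_{pq}(x)}$ for all $p,q,x$.
\item Join all the $a$-vertices in one cycle.
\item For each leg or slot, add a new vertex carrying it. Join this vertex to ten $b$-vertices, and join these ten to each other in five pairs. Use disjoint sets of $b$-vertices for different legs and slots.
\item Join $\ell$ of the $b$-vertices not used in (3) in a cycle.
\end{enumerate}
This is a connected simple graph with $E$ edges. The $a$-vertices have valence $d+2$, the $b$-vertices have valence $d$ or $d+2$, and the new vertices have valence $11$.

We use four colours from $\mathcal S_{d+3}$. The first two go to two adjacent $a$-vertices, the third to the other $a$-vertices, and the fourth to the $b$-vertices of valence $d+2$. Colour the remaining vertices in any fixed way.

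An isomorphism between two of these elliptic graphs preserves the cycle of $a$-vertices and fixes two adjacent vertices of it. So it fixes every $a$-vertex. It then fixes $b_{q,x}$, which is the only $b$-vertex adjacent to both $a_{1,x}$ and $a_{2,x+q}$. Finally it fixes the vertices added in (3), together with their legs and slots. Thus it is the identity, and the two families of permutations agree.

We have found $(N!)^{d(d-2)}$ pairwise non-isomorphic rigid graphs. The logarithm of this number is asymptotic to $\frac{d-2}{d+1}E\log E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\epsilon<1$. Put
\[s=(4g-k)-(3g-3+2n)=g-k+3-2n\ge0.\]
If $s\le4$, take $T=s$ slots of genus $3$. If $s\ge5$, take $T=1$ slot of genus $s+2$. In both cases $\sum_t(h_t-2)=s$. By Theorem \ref{thm:CGP}, there is a constant $c>0$, depending only on $\beta$, such that $\prod_t\dim\cT_{h_t}\ge c\beta^s$.

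Let $E=k-4-2T+2n$. By \eqref{eq:gi}, an elliptic graph with $E$ edges, $n$ legs and these slots has genus $g$ and degree $4g-k$. Since $T\le4$, Lemma \ref{lem:count} applies once $k$ exceeds a constant independent of $g$. Theorem \ref{thm:graphs} then gives
\[b_{4g-k}(g,n)\ge c\,\beta^{g-k+3-2n}\,E^{(1-\epsilon/2)E}.\]
We have $E\ge k-12$. So the right side is at least $\beta^gk^{(1-\epsilon)k}$ once $k$ exceeds a constant depending only on $n$, $\epsilon$ and $\beta$.
\end{proof}

\subsection{Small graphs.}

\begin{proof}[Proof of Theorem \ref{thm:PW}]
Start with one of the graphs in the table below, with $V$ vertices and $E$ edges. Let $a=0$ or $a\ge2$. Add slots so that one vertex has valence $11+2a$ and the others have valence $11$, and choose any colours. There are $T=11V+2a-2E$ slots, and every vertex carries at least one.

Give the slots distinct genera, all at least $7$. The elliptic graph is then rigid. By \eqref{eq:k} its degree is $4g-6-k$, where
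\[k=E+2T-2=22V-3E-2+4a.\]
Keep all the genera fixed but one. Every large $g$ arises in this way, and the varying genus differs from $g$ by a constant. Theorems \ref{thm:graphs} and \ref{thm:CGP} give $b_{4g-6-k}(g,0)\ge\beta^g$ for large $g$. The values of $k$ obtained are as follows.
\[\begin{array}{l|cc|c}
\text{graph}&V&E&k\\\hline
\text{one edge}&2&1&39+4a\\
\text{path}&3&2&58+4a\\
\text{complete graph}&4&6&68+4a\\
\text{path}&4&3&77+4a\\
\text{complete graph minus an edge}&5&9&81+4a
\end{array}\]
The first three rows give $71$ and every $k\ge74$ with $k\not\equiv1\pmod4$. The fourth gives $77$ and every $k\ge85$ with $k\equiv1\pmod 4$. The fifth gives $81$.
\end{proof}

\section{An upper bound for the integral homology.}\label{sec:upper}

We finish with the bound used in Corollary \ref{cor:growth}.

\begin{proposition}\label{prop:upper}
For $k\ge1$, the group $H_{4g-k}(\cM(S_{g,1};\p);\bZ)$ is generated by at most $e^kk^{2g}$ elements. Moreover, $b_{4g-k}(g,0)\le e^kk^{2g}$.
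\end{proposition}

The \emph{length} of a permutation is the least number of transpositions of which it is a product. Let $N_q(p)$ be the free abelian group on the tuples $(\tau_1|\cdots|\tau_q)$ of nontrivial permutations of $\{1,\dots,p\}$ whose lengths sum to $2g$. The boundary is the alternating sum of the ways of multiplying two neighbours whose lengths add.

B\"odigheimer's slit model \cite[Sections 1 and 4]{ABE} provides a finite double complex $Q_{p,q}$ with
\[H^m(Q;\bZ)\cong H_{6g-m}(\cM(S_{g,1};\p);\bZ).\]
Its column $Q_{p,*}$ is a direct summand of $N_*(p)$. The summand is cut out by conditions on the product of the $\tau_l$ and on their common fixed points, and the boundary preserves both. The homology of $N_*(p)$ was determined by Visy \cite{Visy}. We recall the argument in the proof.

\begin{proof}
Call $\max(a,b)$ the \emph{height} of the transposition $(a\,b)$. Every permutation is uniquely a product of transpositions of strictly increasing heights. This \emph{normal form} has minimal length, and its heights are the non-minimal elements of the cycles.

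Any other factorization of minimal length has a lexicographically larger sequence of heights. Indeed, its transpositions form a spanning tree on each cycle. Root each tree at its least element, and match each edge with its endpoint farther from the root. This shows that the sorted heights are termwise at least those of the normal form. The claim follows from the uniqueness of the normal form.

Associate to a tuple the word obtained by concatenating the normal forms of its entries, and filter $N_*(p)$ by the sequence of heights of this word. The associated graded complex is a direct sum over words. For a given word, a bar is optional between two letters where the height strictly increases, and it is forced everywhere else. The summand is therefore acyclic, unless the heights weakly decrease, in which case it is $\bZ$ in degree $2g$. So $H_*(N_*(p))$ is free and concentrated in degree $2g$. Its rank is the coefficient of $x^{2g}$ in $\prod_{l=1}^{p-1}(1-lx)^{-1}$. Evaluating at $x=1/p$ bounds this rank by
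\[p^{2g}\,p^p/p!\le e^pp^{2g}.\]

Hence $Q$ is quasi-isomorphic to a complex of free abelian groups with at most $e^pp^{2g}$ generators in degree $2g+p$, and with none for $p\le1$. Taking $p=k$ proves the first statement.

Integration along the fibre maps $H^{i+2}(M_{g,1};\bQ)$ onto $H^i(M_g;\bQ)$. The Gysin sequence of the bundle of nonzero tangent vectors gives
\[\dim H^m(M_{g,1};\bQ)\le b_{m+1}(g,1)+\dim H^{m+2}(M_{g,1};\bQ).\]
Therefore
\[b_{4g-k}(g,0)\le\sum_{l\ge0}b_{4g-k+3+2l}(g,1)\le\sum_{1\le p\le k-3}e^pp^{2g}\le e^kk^{2g}.\qedhere\]
\end{proof}

\end{document}
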